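\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Assumption}{Assumption}
\newtheorem{Definition}{Definition}
\newtheorem{Claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BR}{\mathrm{BR}}
\newcommand{\ind}{\mathbf{1}}

\title{Private Monitoring and the Folk Theorem with Short-Run Players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The folk theorem fails under public monitoring when some players are short-lived. We show that private monitoring repairs this failure. Suppose the short-run players share an informative signal that the long-run players do not observe perfectly. Then the upper bounds of Fudenberg, Kreps and Maskin and of Fudenberg and Levine disappear, and a single patient player can approach his mixed Stackelberg payoff under complete information. The private signal may be arbitrarily weak or almost public, and no communication or mediator is needed. With conditionally independent signals, we obtain the minmax folk theorem that was previously known for observable mixed actions. The proof uses a hypercontractive inequality to keep the short-run players' distrust from spreading.
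\end{abstract}

\section{Introduction}\label{sec1}

Firms and governments often deal with people whom they meet only once. It has been known since \citet{FKM} that the folk theorem fails in such relationships unless mixed actions are observable. A patient player who randomizes must be willing to take the worst action in the support of his mixture, so he cannot collect the mixture's average payoff. \citet{FL94} show that noise in a public signal causes a further loss, because bad luck has to be punished. Neither loss vanishes with patience. These bounds are the usual benchmark for measuring the value of a reputation.

Both bounds assume public monitoring. The folk theorem has been extended to private monitoring when all players are patient, but those constructions rely on giving every player intertemporal incentives. To our knowledge, it has remained open whether a folk theorem holds under private monitoring when some players are myopic. This paper proves that it does.

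We study any finite number of patient players who face a sequence of myopic opponents. The myopic players' actions are public, and there may be a noisy public signal. In addition, each myopic player receives a signal that statistically identifies the patient players' actions and is seen by her successors. The patient players receive private signals of their own, which may be arbitrarily informative about hers as long as they never rule out one of its values. There are no commitment types, messages or transfers.

Theorem \ref{T1} shows that every interior feasible payoff above a punishment level arises in a sequential equilibrium when the discount factor is high. Feasibility requires the myopic players to best reply, and no other upper bound appears. The punishment level is never above a static Nash payoff, and it is the minmax payoff when signals are conditionally independent. Theorem \ref{T2} shows that with one patient player, the highest equilibrium payoff converges exactly to the mixed Stackelberg payoff. In a product choice example in which public monitoring sustains only the static Nash payoff, an arbitrarily small chance that the firm misreads a customer's experience makes the whole range up to the Stackelberg payoff attainable.

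The main obstacle is contagion. Suppose a patient player is reviewed over a long block. After unusual histories he expects to fail the review and changes his behavior. A myopic player who suspects this stops trusting him. That prospect changes his behavior at further histories, and so on. Under public monitoring, this process destroys the gains from long reviews. We show that private noise halts it: if an event in the myopic players' record is rare, then the histories at which the patient player considers it likely are rarer by a power.

The idea that hiding performance signals lowers the cost of incentives goes back to \citet{AMP}. It underlies the folk theorems with communication of \citet{Compte} and \citet{KM}, and the review strategies of \citet{Mat}. \citet{HO} and \citet{Sug} prove folk theorems without communication. \citet{CZ16,CZ21} allow correlated signals in games with side payments and communication, and show that the gains from linking periods are limited by what becomes self-evident. In all of these papers the monitors are patient or can be paid. Our monitors must play a static best reply at every history.

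Other work raises a patient player's payoff against myopic opponents by adding commitment types \citep{FL92}, private payoff types \citep{Pei}, or institutions that control the public record \citep{Ekm,BQ}. We add none of these, and we take the monitoring structure as given.

We borrow several techniques. Review phases are due to \citet{Rad}, and \citet{LP} combine them with a concentration bound to let a patient player mix in front of myopic opponents under perfect monitoring. Restoring exact incentives through reports of private histories follows \citet{HO} and \citet{Sug}. The recursive step follows \citet{APS} and \citet{FL94}. The contraction of beliefs is related to the one in \citet{CEMS}, and our inequality is a form of the spreading of sets studied by \citet{AG}. What is new is the fixed point argument that turns this inequality into exact myopic best replies, and a way of reporting through actions that never disturbs those best replies.

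Section \ref{sec2} describes the model and Section \ref{sec3} presents the results. Section \ref{sec4} applies them to the product choice game. Section \ref{sec5} discusses the assumptions and the limits of the results, and Section \ref{sec6} concludes. All proofs are in the appendix.

\section{Model}\label{sec2}

Periods are indexed by $t=1,2,\dots$ There are $n\ge1$ long-run players $i=1,\dots,n$ with a common discount factor $\delta\in(0,1)$. In each period a new short-run player, called player $0$, plays once. Player $i$ chooses $a_i\in A_i$, and player $0$ simultaneously chooses $b\in B$. These sets are finite and have at least two elements. Let $A\equiv\prod_iA_i$. Stage payoffs are $u_0(a,b)$ and $u(a,b)\equiv(u_i(a,b))_{i=1}^n$. Player $i$ maximizes the expectation of $(1-\delta)\sum_t\delta^{t-1}u_i(a_t,b_t)$. A public randomization device is available before each period.

After actions are chosen, signals $(z,y,x_1,\dots,x_n)$ are drawn from a finite set according to $q(\cdot|a,b)$. Everyone observes $b$ and the public signal $z\in Z$, where $Z$ may be a singleton. The signal $y\in Y$ is observed by the current and all later short-run players. Player $i$ observes $x_i$ and remembers his own actions. Nothing else is observed. We write $\omega\equiv(b,z,y)$ for what the short-run players learn in a period.

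\begin{Assumption}\label{A1}
There is $\gamma>0$ such that $q(z,y|a,b)\ge\gamma$ for all $(a,b,z,y)$, and $q(y|a,b,z,x_i)\ge\gamma$ for every $i$ and $y$ whenever $(z,x_i)$ has positive probability under $(a,b)$.
\end{Assumption}

\begin{Assumption}\label{A2}
For every $(b,z)$, the distributions $q(\cdot|a,b,z)\in\Delta(Y)$, $a\in A$, are linearly independent.
\end{Assumption}

Assumption \ref{A1} says that signals are noisy and that no long-run player can rule out a value of $y$. Assumption \ref{A2} says that $y$ statistically identifies the long-run players' actions, however weakly.

Let $\alpha\in\prod_i\Delta(A_i)$ denote a profile of mixed actions, and let $\BR(\alpha)\subset B$ be the set of player $0$'s best replies. Our last assumption is a regularity condition.

\begin{Assumption}\label{A3}
Player $0$ has no strictly dominant action. For each $i$ there is $\bar a\in A$ with a unique best reply $\bar b$ such that either
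\begin{enumerate}
\item[(i)] $x_i$ and $y$ are dependent given $(\bar a,\bar b,z)$ for some $z$, or
\item[(ii)] $x_i$ and $y$ are independent given $(a_i,\bar a_{-i},\bar b,z)$ for every $a_i$ and $z$.
\end{enumerate}
\end{Assumption}

Signals are \emph{conditionally independent} if each $x_i$ is independent of $y$ given every $(a,b,z)$. This includes the case in which the long-run players have no private signals. As long as some pure profile has a unique best reply, the second part of Assumption \ref{A3} holds for generic $q$ and also under conditional independence.

Let $E(\delta)\subset\mathbb R^n$ be the set of sequential equilibrium payoffs of the long-run players. Let $\Gamma$ be the set of pairs $(\alpha,\beta)$ with $\beta\in\Delta(\BR(\alpha))$. The feasible set and the minmax payoffs are
\[
V\equiv\overline{\mathrm{co}}\,\big\{u(\alpha,b):\BR(\alpha)=\{b\}\big\},
\qquad
\underline v_i\equiv\min_{(\alpha,\beta)\in\Gamma}\max_{a_i}u_i(a_i,\alpha_{-i},\beta).
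\]
The set $V$ is the convex hull of $u(\Gamma)$ whenever player $0$'s ties can be broken either way by perturbing $\alpha$. For $n=1$, it suffices that each action that is ever a best reply be the unique best reply to some $\alpha$.

\paragraph{Existing Results under Public Monitoring:}
\citet{FKM} show that when mixed actions are observable, the folk theorem holds for the convex hull of $u(\Gamma)$ and the minmax payoffs $\underline v_i$. With $n=1$, the highest payoff is then the \emph{mixed Stackelberg payoff}
\[
\overline v_1\equiv\max_{(\alpha,\beta)\in\Gamma}u_1(\alpha,\beta).
\]
When only realized actions are observable, they show that no equilibrium payoff exceeds
\begin{equation}\label{FKMbound}
\max_{(\alpha,\beta)\in\Gamma}\ \min_{a\in\mathrm{supp}(\alpha)}u_1(a,\beta).
\end{equation}
\citet{FL94} characterize the limit set of perfect public equilibrium payoffs for any $n$, and show that noise can push the highest payoff strictly below (\ref{FKMbound}).

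\section{Results}\label{sec3}

We first define the punishment level. Consider triples $(\alpha,\beta,g)$, where $(\alpha,\beta)\in\Gamma$ and $g$ is a real function of $\omega$. Let
\begin{equation}\label{wdef}
\underline w_i\equiv\inf\big\{u_i(\alpha,\beta)+\E[g|\alpha,\beta]\big\}
\end{equation}
subject to
\begin{equation}\label{wIC}
\mathrm{supp}(\alpha_i)\subset\arg\max_{a_i}\big\{u_i(a_i,\alpha_{-i},\beta)+\E[g|a_i,\alpha_{-i},\beta]\big\}
\end{equation}
and
\begin{equation}\label{wLL}
\E[g\,|\,a_i,\alpha_{-i},b,z,x_i]\ge0
\end{equation}
for every $a_i$ and every $(b,z,x_i)$ that has positive probability under $(a_i,\alpha_{-i},\beta)$.

Here $g$ is a reward that induces player $i$ to take part in his own punishment. Under public monitoring it would have to be nonnegative after every signal. Constraint (\ref{wLL}) asks only that player $i$ expect it to be nonnegative.

\begin{Theorem}\label{T1}
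Suppose Assumptions \ref{A1}--\ref{A3} hold. For every $v$ in the interior of
\[
V^*\equiv\{v\in V: v_i\ge\underline w_i\text{ for all }i\},
\]
there is $\underline\delta<1$ such that $v\in E(\delta)$ for every $\delta>\underline\delta$.
\end{Theorem}

\begin{Proposition}\label{P1}
Suppose Assumptions \ref{A1} and \ref{A2} hold. Then $\underline w_i$ is at least $\underline v_i$, and is at most player $i$'s payoff in any static Nash equilibrium. Moreover, $\underline w_i=\underline v_i$ if signals are conditionally independent, or if the minimum defining $\underline v_i$ is attained at a profile where player $i$ best replies.
\end{Proposition}

Under either condition in Proposition \ref{P1}, Theorem \ref{T1} is a minmax folk theorem. Noisy private signals of realized actions then deliver the payoffs that \citet{FKM} obtain by making mixed actions observable.

For intuition, suppose we want a single patient player to obtain nearly $u_1(\alpha,b^*)$, where $b^*$ is the unique best reply to $\alpha$. For a long block, the short-run players estimate his payoff from their signals. His continuation value offsets the estimate, which makes him indifferent between all actions. Since his continuation value cannot rise above the best equilibrium payoff, this is infeasible when the estimate is unusually low. He is instead penalized in that event, and also when a short-run player departs from $b^*$. Call these events failures.

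As long as he considers failure very unlikely, small bonuses restore his exact indifference and he plays $\alpha$. Otherwise he does whatever is optimal. Suppose there is no public signal and failure has a small probability $p$. Because he sees the short-run players' signals only through noise, the probability that he ever becomes worried is roughly $p^{1+\eta}$ for some $\eta>0$. The probability that the short-run players come to suspect this is not much larger, and is therefore far below $p$. Thus rare failure is self-confirming. Under public monitoring the two probabilities are of the same order, and the argument breaks down.

With one long-run player, the construction reaches the highest payoff that is possible under any monitoring structure.

\begin{Theorem}\label{T2}
Suppose $n=1$, Assumptions \ref{A1}--\ref{A3} hold, and each action of player $0$ that is ever a best reply is the unique best reply to some $\alpha$.
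\begin{enumerate}
\item $\sup E(\delta)\le\overline v_1$ for every $\delta$, and $\sup E(\delta)\to\overline v_1$ as $\delta\to1$.
\item If $|B|=2$ and $\underline w_1=\underline v_1$, then $E(\delta)$ converges to $[\underline v_1,\overline v_1]$ in the Hausdorff metric.
\end{enumerate}
\end{Theorem}

\section{Economic Applications}\label{sec4}

In the product choice game of \citet{MS}, a firm chooses high or low effort, and each consumer buys a high-end or a low-end product:
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & $h$ & $l$\\ \hline
$H$ & $2,3$ & $0,2$\\ \hline
$L$ & $3,0$ & $1,1$\\ \hline
\end{tabular}
\end{center}
A consumer is willing to choose $h$ when high effort has probability at least $1/2$. Hence $\overline v_1=5/2$, while the perfect monitoring bound (\ref{FKMbound}) is $2$. The static equilibrium $(L,l)$ gives $\underline w_1=\underline v_1=1$.

Suppose the only signal is public, and is good with probability $p_H$ after $H$ and $p_L$ after $L$, where $0<p_L<p_H<1$. It is standard that the firm's payoff is then at most
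\[
\max\Big\{1,\ 2-\frac{1-p_H}{p_H-p_L}\Big\}
\]
at every discount factor. For $p_H=0.6$ and $p_L=0.4$, the only equilibrium payoff is $1$. Theorem \ref{T2} applies to two small changes in this environment.

\paragraph{Word of Mouth:}
Suppose the signal is the consumer's experience, which she passes on to later consumers. The firm misreads it with probability $\varepsilon$.

\begin{Claim}
For every $\varepsilon\in(0,1/2]$, the firm's equilibrium payoff set converges to $[1,5/2]$.
\end{Claim}

A patient firm can therefore do better when it is slightly unsure of what its customers have seen than when its effort is perfectly observed.

\paragraph{Public Ratings:}
Suppose instead that the signal stays public, as a rating would. Consumers also share an impression that the firm does not see. Given effort, the impression is independent of the rating, and it is good with probability $1/2+\varepsilon$ after $H$ and $1/2-\varepsilon$ after $L$.

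\begin{Claim}
For every $\varepsilon\in(0,1/2)$, the firm's equilibrium payoff set converges to $[1,5/2]$.
\end{Claim}

Thus a platform need not hide or coarsen its ratings to make these payoffs attainable. It is enough that some information circulates only among consumers.

\section{Discussions of Assumptions and Results}\label{sec5}

\paragraph{The Role of the Assumptions:}
The public monitoring bounds show that Assumption \ref{A1} cannot be dropped, since one could then take $x_i=y$. They also show that Assumption \ref{A2} cannot be dropped, since $y$ could then be uninformative. Assumption \ref{A3} is used only to let the players convey information through their actions.

\paragraph{Order of Limits:}
We fix the monitoring structure and then let $\delta\to1$. The blocks in our construction grow longer as $y$ becomes weaker or closer to public. The results make no claim that a small amount of private information matters at a fixed discount factor.

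\paragraph{What Remains Open:}
Theorem \ref{T1} is an inclusion. When $\underline w_i>\underline v_i$, we do not determine whether payoffs below $\underline w_i$ are attainable. When $n\ge2$, private signals can also correlate the long-run players' actions, so we do not claim that every equilibrium payoff lies in $V$. Finally, the proof uses public randomization and the public observability of the short-run players' actions.

\section{Conclusion}\label{sec6}

The known upper bounds on payoffs in games with short-run players depend on the patient players knowing exactly what their opponents have observed. When the opponents hold identifying information that is even slightly private, those bounds disappear in the patient limit. In particular, the mixed Stackelberg payoff can be approached without incomplete information. In such environments, commitment types are needed only to rule out low payoffs, and not to make high ones possible.

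\appendix

\section{Overview of Proofs}\label{appA}

\paragraph{Estimators:}
By Assumption \ref{A2}, every function $F(a,b,z)$ has an \emph{estimator} $\widehat F(\omega)$, which can be chosen linearly in $F$, such that $\E[\widehat F(\omega)|a,b,z]=F(a,b,z)$. Vector-valued functions are estimated coordinatewise. In particular, $\widehat u$ estimates $u$.

\paragraph{Beliefs:}
Beliefs are the limits of those obtained when each player trembles uniformly, with the same vanishing probability at every history. By Assumption \ref{A1}, the short-run players never detect a deviation by a long-run player.

\begin{Definition}
A \emph{block for $w\in\mathbb R^n$} consists of a random length $\Theta\ge1$, strategies for periods $1,\dots,\Theta$, and a transfer $r\in\mathbb R^n$. Whether a period belongs to the block is publicly known before actions are chosen in it. The transfer is a function of what the short-run players observe in the block. We require that player $0$ best replies at every history, that each player $i$ is sequentially rational for the payoff
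\[
U_i\equiv\sum_{t\le\Theta}\delta^{t-1}\big(u_i(a_t,b_t)-w_i\big)+r_i,
\]
and that $\E U_i=0$.

For a unit vector $\lambda$, the pair $(w,\lambda)$ is \emph{supportable} if for every $M>0$ there are $\bar\Theta$ and $\bar r$ such that, for all $\delta$ close enough to $1$, there is a block for $w$ in which $\Theta\le\bar\Theta$, $\|r\|\le\bar r$ and $\lambda\cdot r\le-M$ at every outcome.
\end{Definition}

\begin{Lemma}\label{Lrec}
Let $W\subset\mathbb R^n$ be a closed ball. If $(w,\lambda)$ is supportable whenever $w$ is a boundary point of $W$ with outward unit normal $\lambda$, then $W\subset E(\delta)$ for all $\delta$ close enough to $1$.
\end{Lemma}

\begin{Lemma}\label{Lsup}
If $w$ is in the interior of $V^*$, then $(w,\lambda)$ is supportable for every unit vector $\lambda$.
\end{Lemma}

Theorem \ref{T1} follows by taking a small ball around $v$. Appendix \ref{appB} proves Lemma \ref{Lrec}. Appendix \ref{appC} shows how a long-run player can report his history. Appendices \ref{appD} and \ref{appE} prove Lemma \ref{Lsup}. The main case is the coordinate direction $\lambda=e_j$, which uses the following inequality.

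\begin{Lemma}\label{Lhyp}
For every $\gamma\in(0,1)$ there is $\eta>0$ with the following property. Let $(s_k,y_k)_{k\le T}$ be independent finite-valued pairs with $\Pr(y_k=y|s_k)\ge\gamma$ for all $y\in Y$. Then every $f:Y^T\to[0,1]$ satisfies
\[
\E\Big[\E[f|s_1,\dots,s_T]^{2+2\eta}\Big]\le(\E f)^{1+\eta}.
\]
\end{Lemma}

\begin{proof}
Let $\nu_k$ be the law of $y_k$. All its atoms are at least $\gamma$. Let $Nf(y')$ be the expectation of $f$ when each coordinate $y'_k$ is independently kept with probability $1-\gamma$ and otherwise redrawn from $\nu_k$. The General Hypercontractivity Theorem \citep[Chapter 10]{OD} states that on a product of finite probability spaces whose atoms are all at least $\gamma$, we have $\|Nf\|_\ell\le\|f\|_2$ whenever $\ell>2$ and
\[
1-\gamma\le(\ell-1)^{-1/2}\gamma^{1/2-1/\ell}.
\]
The right side tends to $1$ as $\ell\downarrow2$, so the condition holds for some $\ell=2+2\eta$.

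Write the law of $y_k$ given $s_k$ as $\gamma\nu_k+(1-\gamma)\nu'_k(\cdot|s_k)$, and draw $y'_k$ from $\nu'_k(\cdot|s_k)$. The $y'_k$ are independent with laws $\nu_k$, and $\E[f|s_1,\dots,s_T]=\E[Nf(y')|s_1,\dots,s_T]$. By Jensen's inequality, the $\ell$th moment of this variable is at most $\|Nf\|_\ell^\ell\le(\E f^2)^{1+\eta}\le(\E f)^{1+\eta}$.
\end{proof}

\section{Proof of Lemma \ref{Lrec}}\label{appB}

\paragraph{Uniform Bounds:}
Assume $\delta\ge1/2$, and let $C_0\equiv n2^n\max_{w\in W,\omega}\|w-\widehat u(\omega)\|$. Apply supportability with $M=C_0+2$. A block for $w$ becomes a block for $w'$ if we add $\sum_{t\le\Theta}\delta^{t-1}(w'-w)$ to the transfer. By compactness, there are therefore common bounds $\bar\Theta$ and $\bar r$ such that, for all $\delta$ near $1$, every boundary point $w$ has a block with $\lambda\cdot r\le-C_0-1$, where $\lambda$ is its outward normal.

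\paragraph{Announcements:}
The closed sets $\{\alpha:b\in\BR(\alpha)\}$ cover a connected set. Since no action is strictly dominant, two of them intersect. So there is $\alpha^\dagger$ with two best replies $b^0\ne b^1$.

Play is divided into cycles. A cycle starts with a public target $w$ on the boundary of $W$ and a balance $\mu\in\mathbb R^n$ that is known to the short-run players, with $\|\mu\|\le C_0$. The first balance is $0$. The players first play the block for $w$, ignoring earlier history.

Extend $\lambda=\lambda^1$ to an orthonormal basis $\lambda^1,\dots,\lambda^n$. In this basis, $r+\mu$ lies in the box $[-H,-1]\times[-H,H]^{n-1}$, where $H\equiv\bar r+C_0+1$. The block is followed by $n$ periods in which the long-run players play $\alpha^\dagger$. In the $k$th of them, $b^1$ selects the upper endpoint of the $k$th side of the box, and any other action selects the lower endpoint. Player $0$ mixes between $b^0$ and $b^1$ so that the expected endpoint is $\lambda^k\cdot(r+\mu)$. This is a best reply. The result is a public vertex $\tilde r$ of the box with conditional mean $r+\mu$. Set
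\[
w'\equiv w+(1-\delta)\delta^{-\Theta-n}\tilde r,
\qquad
\mu'\equiv\sum_{k=1}^n\delta^{k-1-n}\big(w-\widehat u(\omega_{\Theta+k})\big).
\]
Then $\|\mu'\|\le C_0$. Since $\tilde r$ is bounded and $\lambda\cdot\tilde r\le-1$, we have $w'\in W$ for all $\delta$ near $1$, uniformly in $w$. The next cycle has balance $\mu'$ and a target drawn publicly from two boundary points with mean $w'$. The first target is drawn in the same way from the desired payoff.

\paragraph{Incentives:}
Write $u_t$ for $u(a_t,b_t)$. Direct substitution gives
\begin{multline*}
(1-\delta)\sum_{t\le\Theta+n}\delta^{t-1}u_t+\delta^{\Theta+n}\big(w'+(1-\delta)\mu'\big)-\big(w+(1-\delta)\mu\big)\\
=(1-\delta)\Big[U+(\tilde r-r-\mu)+\sum_{t=\Theta+1}^{\Theta+n}\delta^{t-1}\big(u_t-\widehat u(\omega_t)\big)\Big].
\end{multline*}
Given everything up to the end of the block, the last two terms have mean zero, and no later action of a long-run player changes their conditional mean. Also $\E U_i\le0$ under every strategy of player $i$, with equality under the prescribed one. Summing over cycles shows that, given any complete past, his continuation payoff at the start of a cycle is $w_i+(1-\delta)\mu_i$, and that no strategy gives more. Within a cycle he therefore maximizes $\E U_i$ during the block and is indifferent during the announcements. His belief about $\mu$ affects only an additive constant. The strategies thus form a sequential equilibrium with the desired payoff. \qed

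\section{Audits and Reports}\label{appC}

Fix a long-run player $j$. From now on $T$ is a large integer, constants do not depend on $T$ or $\delta$, and
\[
\rho\equiv T^{-2},\qquad\kappa\equiv T^{-6},\qquad\zeta\equiv T^{-7}.
\]
For $a\in A_j$, let $\iota_a(\omega)$ be the estimator of the indicator that $j$ plays $a$.

If $j$ reported his history directly through his actions, the short-run players' reactions could reveal the signals against which the report is checked. We avoid this by letting him speak only when a rare private event occurs.

\begin{Lemma}\label{Laudit}
Let $S$ be a finite set. For large $T$ and $1\le t\le T$, there is a procedure, called an \emph{audit}, that lasts $O(T^2)$ periods and prescribes constant actions to all players other than $j$. It produces a message $m\in S^t$ and a charge of absolute value $O(T^2)$, both of which are functions of what the short-run players observe during the audit. For $F:S^t\to[-1/3,1/3]$, let $\Lambda(F)$ be the maximum of $\E[F(m)-\text{charge}]$ over $j$'s strategies. Then:
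\begin{enumerate}
\item $\Lambda(F)=\max_{P\in\mathcal P}\sum_mP(m)F(m)$ for a finite set $\mathcal P\subset\Delta(S^t)$ that does not depend on $F$, and $\max F-\zeta\le\Lambda(F)\le\max F$.
\item Optimal strategies for $j$ can be chosen so that player $0$'s prescribed action is a best reply throughout the audit, whatever she believes about $F$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $(\bar a,\bar b)$ from Assumption \ref{A3}. The others play $(\bar a_{-j},\bar b)$. Choose $\varepsilon_0\in(0,1)$ so that $\bar b$ is a best reply whenever $\bar a$ has probability at least $1-\varepsilon_0$. Let $\bar\iota\equiv1-\iota_{\bar a_j}$. The audit is a sequence of rounds. Each round has $N$ preparatory periods followed by one decision period.

\emph{Case (i).} Consider $j$'s possible posteriors about $\omega$ after a period of $(\bar a,\bar b)$. For some $z$, at least two distinct posteriors are consistent with $z$. Let $\bar s$ be an extreme point among these. It is also extreme among all the posteriors, because different values of $z$ give disjoint supports. Hence there is a function $g(\omega)$ with $\bar s\cdot g=0$ and $s\cdot g\ge1$ for each of the other posteriors $s$. The charge for the round is
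\[
(N\|g\|_\infty+1)\sum_{k\le N}\bar\iota(\omega_k)+\bar\iota(\omega_{N+1})\sum_{k\le N}g(\omega_k).
\]
Player $j$ is \emph{free} if his posterior is $\bar s$ in all $N$ preparatory periods. He \emph{obeys} if he plays $\bar a_j$ in these periods, and also in the decision period unless he is free.

The expected charge is unchanged if we replace each $\bar\iota(\omega_k)$ by the indicator that he departs from $\bar a_j$ in period $k$, and each $g(\omega_k)$ by its posterior mean. The resulting quantity is $0$ if he obeys and at least $1$ otherwise. By Assumption \ref{A1}, every $\omega$ consistent with $\bar s$ is consistent with another posterior. So if he obeys, player $0$ assigns probability at most $c_0^N$ to his being free, for a constant $c_0<1$.

\emph{Case (ii).} After the preparatory periods, a string $(a'_1,\dots,a'_N)\in A_j^N$ is drawn publicly and uniformly. Player $j$ is \emph{free} if it matches his preparatory actions. He \emph{obeys} if he plays $\bar a_j$ in the decision period unless he is free. The charge for the round is
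\[
\bar\iota(\omega_{N+1})\Big(1-\prod_{k\le N}\iota_{a'_k}(\omega_k)\Big).
\]
By the independence in (ii), its expectation is the probability that he disobeys. His preparatory actions do not affect the probability of being free, and the message defined below does not use the preparatory signals. So it is optimal for him to draw these actions independently from a fixed full-support distribution that puts probability $1-\varepsilon_0$ on $\bar a_j$, and we let him do so. By Assumption \ref{A1}, player $0$ again assigns probability at most $c_0^N$ to his being free, for a constant $c_0<1$.

In both cases, fix $N$ with $c_0^N\le\varepsilon_0$. Disobedience costs at least $1$, while $F$ varies by at most $2/3$. Hence there is an optimal strategy that always obeys, which proves the second statement. Let $\mathcal P$ be the set of message distributions induced by obedient pure strategies.

It remains to define the message. Encode $S^t$ with $O(T)$ bits, and assign $T$ rounds to each bit. Let $\pi_0>0$ be the probability that an obedient player is free in a round. Read a bit as $1$ if the average of $\bar\iota(\omega_{N+1})$ over its rounds exceeds $\pi_0/2$. Assign unused bit strings to an arbitrary message. Player $j$ can send $0$ by playing $\bar a_j$ in every decision period, and $1$ by playing a fixed other action whenever he is free. By Hoeffding's inequality, the probability of any error is exponentially small in $T$, and hence below $\zeta$.
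\end{proof}

\paragraph{Types:}
Suppose the other players use $(\alpha_{-j},\beta)$ independently in each period. Player $j$'s \emph{type} $s_k$ is his posterior about $\omega_k$ given his action and observations in period $k$. Let $S$ be the finite set of possible types, and write $s^t\equiv(s_1,\dots,s_t)$, and similarly $\omega^t$ and $z^t$. Given the past and his action $a\in A_j$, the law of $(s_k,\omega_k)$ depends only on $a$. Given his entire history, $\omega_1,\dots,\omega_t$ are independent with laws $s_1,\dots,s_t$. We therefore identify his history with $h=s^t$, which also determines $z^t$.

We use a centered quadratic scoring rule,
\[
\mathrm{sc}(s,\omega)\equiv2s(\omega)-\|s\|_2^2-\sum_{a\in A_j}\E\big[\|s_1\|_2^2\,\big|\,a\big]\,\iota_a(\omega).
\]
A type $s$ who reports $s'$ loses $\|s-s'\|_2^2$ in expected score. The expected score of a truthful report is zero given any action.

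A \emph{bonus scheme} assigns a number $\xi(h,a)\in[-\kappa,\kappa]$ to each history $h$ of length less than $T$ and each $a\in A_j$. For $m\in S^t$, let
\[
\Pi(m,\omega^t)\equiv T^{-2}\sum_{k\le t}\mathrm{sc}(m_k,\omega_k)+T^2\sum_{k\le t}\sum_{a\in A_j}\xi(m^{k-1},a)\,\iota_a(\omega_k).
\]
For $h\in S^t$, let $F_h(m)\equiv\E[\Pi(m,\omega^t)|h]$ and $\overline\Pi(h)\equiv F_h(h)$.

\begin{Lemma}\label{Lreport}
For large $T$ and every bonus scheme, $|\Pi|\le1/3$ and $\max F_h=\overline\Pi(h)$. Moreover, $\overline\Pi(\varnothing)=0$, and if $j$ plays $a$ at $h$ and then has type $s$,
\begin{equation}\label{increment}
\E\big[\rho\overline\Pi(h,s)\,\big|\,a\big]=\rho\overline\Pi(h)+\xi(h,a).
\end{equation}
\end{Lemma}

\begin{proof}
The first term of $\Pi$ is $O(T^{-1})$ and the second is $O(T^{-3})$. Any false report lowers the expectation of the first term by at least a positive constant times $T^{-2}$. Equation (\ref{increment}) follows from the centering of the score and the definition of $\iota_a$.
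\end{proof}

\paragraph{Conventions:}
In the blocks for $\lambda=\pm e_j$, each player $i\ne j$ receives $r_i=\sum_{t\le\Theta}\delta^{t-1}(w_i-\widehat u_i(\omega_t))$. He is then indifferent at every history, whatever the others do, and $\E U_i=0$. If player $0$ takes an action for which a block makes no provision, the block ends with transfer $-M\lambda$. No long-run player can cause this event. At histories of $j$ where we do not specify play, he chooses an optimal continuation.

\section{Proof of Lemma \ref{Lsup}: Directions Other Than $e_j$}\label{appD}

\paragraph{At Least Two Nonzero Coordinates:}
Since $w$ is interior to $V$, there is $(\alpha,b)$ with $\BR(\alpha)=\{b\}$ and $\lambda\cdot u(\alpha,b)>\lambda\cdot w$. We balance transfers as in \citet{AGV}. For each $i$, choose $k(i)\ne i$ with $\lambda_{k(i)}\ne0$, and let
\[
g(a)\equiv\sum_i\big(u_i(\alpha,b)-u_i(a_i,\alpha_{-i},b)\big)\Big(e_i-\frac{\lambda_i}{\lambda_{k(i)}}e_{k(i)}\Big).
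\]
Then $\lambda\cdot\widehat g=0$. Against $(\alpha_{-i},b)$, every action of player $i$ gives $u_i+\widehat g_i$ the expected value $u_i(\alpha,b)$. So playing $(\alpha,b)$ for $T$ periods, with $r=\sum_{t\le T}\delta^{t-1}(\widehat g(\omega_t)+w-u(\alpha,b))$, is a block for $w$. It has $\lambda\cdot r\le-M$ for large $T$ and $\delta$ near $1$.

\paragraph{Direction $-e_j$:}
Since $w_j>\underline w_j$, there is $(\alpha,\beta,g)$ that satisfies (\ref{wIC}) and (\ref{wLL}) and has value $w_j-2\Delta$ for some $\Delta>0$. The players play $(\alpha,\beta)$ for $T$ periods. Then, with probability $\rho$, a public draw starts an audit with messages in $S^T$. Otherwise the block ends.

Let $X\equiv\sum_{t\le T}\delta^{t-1}(g(\omega_t)+2\Delta)$ and
\[
r_j\equiv\max\{X,\Delta T/2\}-\rho D+\ind\{\text{audit}\}\Big(D+\Pi(m,\omega^T)-\text{charge}+\sum_{T<t\le\Theta}\delta^{t-1}\big(w_j-\widehat u_j(\omega_t)\big)\Big).
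\]
Here $D=O(T^2)$ is chosen so that the last bracket is always nonnegative. Thus $r_j\ge\Delta T/2-\rho D\ge M$ for large $T$.

With optimal play in the audit, $j$'s expected payoff is
\begin{equation}\label{lowpay}
\E\sum_{t\le T}\delta^{t-1}\big(u_j(a_t,b_t)+g(\omega_t)+2\Delta-w_j\big)+\E\big[\rho\overline\Pi(s^T)-L(s^T)\big],
\end{equation}
where
\[
L(h)\equiv\rho\overline\Pi(h)-\rho\Lambda(F_h)-\E\big[(\Delta T/2-X)^+\,\big|\,h\big].
\]
If $\delta^T\ge1/2$, then (\ref{wLL}) gives $\E[X|h]\ge\Delta T$ for \emph{every} $h\in S^T$. By Hoeffding's inequality, the last term in $L$ is exponentially small in $T$, uniformly in $h$. Lemmas \ref{Laudit} and \ref{Lreport} then give $|L|\le\kappa$ for every bonus scheme.

Set $\xi(h,\cdot)=0$ when $h$ is shorter than $T-1$. Since $L$ is continuous in $\xi$, Brouwer's theorem gives bonuses with $\xi(h,a)=\E[L(h,s)|a]$ for all $h\in S^{T-1}$ and $a\in A_j$. By (\ref{increment}), the second expectation in (\ref{lowpay}) is then zero, and its conditional value at any history does not depend on $j$'s strategy. By (\ref{wIC}), playing $\alpha_j$ maximizes the first expectation at every history and makes it zero. Player $0$ best replies because she always faces $\alpha$ in the first $T$ periods, and by Lemma \ref{Laudit} thereafter.

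\section{Proof of Lemma \ref{Lsup}: Direction $e_j$}\label{appE}

Choose $(\alpha,b^*)$ with $\BR(\alpha)=\{b^*\}$ and $u^*\equiv u_j(\alpha,b^*)=w_j+2\Delta$ for some $\Delta>0$. By a small perturbation, we may assume that $\underline\alpha\equiv\min_a\alpha_j(a)>0$. Types are defined relative to $(\alpha_{-j},b^*)$. Let $Q$ be the law of $T$ independent plays of $(\alpha,b^*)$.

Let $\tilde u$ be the estimator of the function
\[
(a,b,z)\mapsto u^*+\frac{u_j(a,b)-u^*}{|Z|\,q(z|a,b)}.
\]
Then $\E[\tilde u|a,b]=u_j(a,b)$ for every action profile, and $\E_Q[\tilde u|z]=u^*$ for every $z$. Call $\omega^t$ \emph{bad} if $\sum_{k\le t}\tilde u(\omega_k)<t(w_j+\Delta)$, and \emph{good} otherwise. By Hoeffding's inequality, there is $c>0$ such that
\begin{equation}\label{hoeff}
Q(\omega^t\text{ is bad}\,|\,z^T)\le e^{-ct}\quad\text{for all $t\le T$ and all $z^T$.}
\end{equation}
Let $p\equiv e^{-cT}$ and $\theta\equiv c/(c+\ln(1/\gamma))$, so that $p\gamma^{-\theta T}=p^\theta$. In the rest of this appendix, $a$ denotes an action of player $j$.

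\paragraph{Step 1: The Block.}
Let $\mathcal X$ be the set of functions $\chi$ that assign a number in $[0,1]$ to each history $\omega^t$ with $0\le t<T$ in which only $b^*$ was played, and that satisfy
\begin{equation}\label{budget}
\sum_{t<T}\E_Q\chi(\omega^t)\le p.
\end{equation}
For $\chi\in\mathcal X$ and $t<T$, let $\bar\chi(z^t)\equiv\E_Q[\chi(\omega^t)|z^t]$ and
\[
\tau(z^t)\equiv\min\Big\{1,\big(p^{-\theta}\bar\chi(z^t)-1\big)^+\Big\},
\qquad
\chi^\circ(\omega^t)\equiv\frac{2p^\theta\,\chi(\omega^t)}{\max\{2p^\theta,\bar\chi(z^t)\}}.
\]
Let $\tau(z^T)\equiv1$. These quantities are continuous in $\chi$, and $\chi^\circ=\chi$ wherever $\tau<1$. For $t<\theta T$ we have $\bar\chi(z^t)\le p\gamma^{-t}\le p^\theta$, so $\tau(z^t)=0$.

The block starts with a main phase. After $t$ periods, a public draw \emph{closes} this phase with probability $\tau(z^t)$. Otherwise, in period $t+1$, player $j$ plays some mixed action $\sigma(s^t)$ and the other long-run players play $\alpha_{-j}$. Player $0$ plays $b^*$ with probability $1-\chi^\circ(\omega^t)$, and otherwise plays her best alternative to it. We call any action other than $b^*$ a \emph{defection}. A defection ends the block after that period. If the phase closes at $t$, an audit with messages in $S^t$ follows with probability $\rho$, and then the block ends.

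Let $C_1\equiv\max_\omega|w_j-\tilde u(\omega)|$ and $K\equiv(C_1+\Delta)T$. Let $D=O(T^2)$ bound the sum of $1$, the absolute value of the charge, and $C_1$ times the length of an audit. Define $G\equiv-K$ after a defection. If the phase closes at $t$, define
\[
G\equiv-K\ind\{\omega^t\text{ is bad}\}+\rho D+\ind\{\text{audit}\}\big(\Pi(m,\omega^t)-\text{charge}-D\big).
\]
The transfer is
\begin{equation}\label{uptransfer}
r_j\equiv\sum_{t\le\Theta}\delta^{t-1}\big(w_j-\tilde u(\omega_t)\big)+G-\bar G,
\end{equation}
where the constant $\bar G$ is the maximum of $\E G$ over $j$'s strategies. Player $j$ thus maximizes $\E G$, and $\E U_j=0$ when he does so. It remains to choose $(\sigma,\xi,\chi)$. The choice will not depend on $\delta$.

\paragraph{Step 2: Player $j$'s Problem.}
Imagine that play against $(\alpha_{-j},b^*)$ continues after a defection, without affecting $G$. Let $\psi(\omega^t)\equiv\prod_{k<t}(1-\chi^\circ(\omega^k))$ be the probability that no defection has occurred. For $h\in S^t$, let
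\[
\phi_0(h)\equiv\E\big[1-\psi(\omega^t)\ind\{\omega^t\text{ is good}\}\,\big|\,h\big],
\qquad
F^\psi_h(m)\equiv\E\big[\psi(\omega^t)\Pi(m,\omega^t)\,\big|\,h\big].
\]
By Lemma \ref{Laudit}, $\Lambda$ is positively homogeneous. So if the imagined phase closes at $h$ and $j$ plays optimally in the audit, the expected value of $G$ is $-K\phi_0(h)+\rho\Lambda(F_h^\psi)$. Write this as $\rho\overline\Pi(h)-L(h)$. Since $|F^\psi_h-F_h|\le\phi_0(h)/3$, Lemmas \ref{Laudit} and \ref{Lreport} give
\begin{equation}\label{Lbound}
0\le L(h)\le2K\phi_0(h)+\zeta.
\end{equation}
By (\ref{increment}), $j$'s optimal value at $h$, before the public draw, is $\rho\overline\Pi(h)+J(h)$. Here $J=-L$ on $S^T$, and for shorter histories
\[
J(h)=-\tau(z^t)L(h)+\big(1-\tau(z^t)\big)\max_aR(h,a),
\qquad
R(h,a)\equiv\xi(h,a)+\E[J(h,s)|a].
\]
The function $R$ is continuous in $(\xi,\chi)$.

After a defection, $G$ is constant. Conditioning on the absence of past defections therefore changes $j$'s objective only by an increasing affine transformation. This event has positive probability at every $h$, since $\E_Q[1-\psi|z^t]\le2Tp^\theta<1$ and $y^t$ has full support given $h$. Hence $\sigma$ is sequentially rational in the actual block if each $\sigma(h)$ is supported on $\arg\max_aR(h,a)$.

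\paragraph{Step 3: A Fixed Point.}
Let $P_\sigma$ be the law of $T$ periods in which $j$ follows $\sigma$ against $(\alpha_{-j},b^*)$. Let $\pi_\sigma(\omega^t)\in\Delta(A_j)$ be the $P_\sigma$-conditional law of his next action given $\omega^t$. It is continuous in $\sigma$ by Assumption \ref{A1}. The probabilities of closing and of defection depend only on the short-run players' history, so $\pi_\sigma$ is also their forecast in the actual block. Player $0$'s gain from defecting is
\[
d_\sigma(\omega^t)\equiv\max_{b\ne b^*}u_0\big(\pi_\sigma(\omega^t),\alpha_{-j},b\big)-u_0\big(\pi_\sigma(\omega^t),\alpha_{-j},b^*\big).
\]
Let $\Xi\equiv\{x\in[-\kappa,\kappa]^{A_j}:\alpha_j\cdot x=0\}$. By Kakutani's theorem, there is $(\sigma,\xi,\chi)$ such that:
\begin{enumerate}
\item[(a)] each $\sigma(h)$ maximizes $\sigma(h)\cdot R(h,\cdot)$ over $\Delta(A_j)$;
\item[(b)] each $\xi(h,\cdot)$ minimizes $\sigma(h)\cdot\xi(h,\cdot)$ over $\Xi$;
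\item[(c)] $\chi$ maximizes $\sum_{t<T}\E_Q[\chi(\omega^t)d_\sigma(\omega^t)]$ over $\mathcal X$.
\end{enumerate}
Indeed, each problem has a fixed compact convex domain and a linear objective whose coefficients are continuous in $(\sigma,\xi,\chi)$. Condition (a) gives $j$'s incentives. We next show that (\ref{budget}) does not restrict the maximum in (c).

\paragraph{Step 4: Failure Is Rare.}
Let
\[
f(\omega^T)\equiv\min\Big\{1,\ \sum_{t<T}\chi^\circ(\omega^t)+\sum_{t\le T}\tau(z^t)\ind\{\omega^t\text{ is bad}\}\Big\},
\qquad\phi(h)\equiv\E_Q[f|h].
\]
Given $\omega^T$, the number $f$ bounds the probability that the main phase ends in a defection or closes at a bad history. We have $\E_Q[\chi^\circ(\omega^t)|z^T]\le2p^\theta$ and $\chi^\circ\le\chi$. Also, $\tau$ vanishes before $\theta T$, and $\tau\le p^{-\theta}\bar\chi$ before $T$. Together with (\ref{hoeff}) and (\ref{budget}), these facts give
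\[
\E_Q[f|z^T]\le3Tp^\theta\quad\text{for every }z^T,\qquad\E_Qf\le3p.
\]
Apply Lemma \ref{Lhyp} conditionally on $z^T$, and then Jensen's inequality. For every $t\le T$,
\begin{equation}\label{moment}
\E_Q\big[\phi(s^t)^{2+2\eta}\big]\le\E_Q\Big[\E_Q[f|z^T]^{1+\eta}\Big]\le3p\,(3Tp^\theta)^\eta.
\end{equation}

\paragraph{Step 5: Departures from $\alpha_j$ Are Much Rarer.}
Since $0\in\Xi$, condition (b) gives $\sigma(h)\cdot\xi(h,\cdot)\le0$. With (a) and $L\ge0$, backward induction yields $R\le0$ and $J\le0$. On the other hand, $j$ can play $\alpha_j$ from $h$ onward. The bonuses then have mean zero, and the expected value of $\phi_0$ at closing is at most $\phi(h)$. So (\ref{Lbound}) gives
\[
J(h)\ge-2K\phi(h)-\zeta.
\]

Suppose $\sigma(h)\ne\alpha_j$. Then $x\mapsto\sigma(h)\cdot x$ is a nonzero linear function on $\{x:\alpha_j\cdot x=0\}$, so its minimizer over $\Xi$ has a coordinate equal to $\kappa$ or $-\kappa$. Since $\alpha_j\cdot\xi(h,\cdot)=0$, some action $a$ has $\xi(h,a)\ge\underline\alpha\kappa$. Also $\E[\phi(h,s)|a]\le\phi(h)/\underline\alpha$. Therefore
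\[
0\ge R(h,a)\ge\underline\alpha\kappa-\zeta-2K\phi(h)/\underline\alpha.
\]
For large $T$ this implies $\phi(h)\ge T^{-8}$.

Let $p^*$ be the $Q$-probability of reaching a history $h$ with $\sigma(h)\ne\alpha_j$. By Markov's inequality and (\ref{moment}),
\begin{equation}\label{exit}
p^*\le T^{17+16\eta}\cdot3p\,(3Tp^\theta)^\eta=o(p/T).
\end{equation}

\paragraph{Step 6: Player $0$'s Incentives.}
The laws $P_\sigma$ and $Q$ can be coupled so that their paths agree with probability at least $1-p^*$. Their $\ell_1$ distance is thus at most $2p^*$. Writing $a$ for $j$'s action in period $t+1$, the triangle inequality gives
\[
\E_Q\|\pi_\sigma(\omega^t)-\alpha_j\|_1\le\sum_{\omega^t}\big|Q(\omega^t)-P_\sigma(\omega^t)\big|+\sum_{\omega^t,a}\big|P_\sigma(\omega^t,a)-Q(\omega^t,a)\big|\le4p^*.
\]
Since $b^*$ is the unique best reply to $\alpha$, there is a constant $\varepsilon>0$ such that $d_\sigma<0$ whenever $\|\pi_\sigma-\alpha_j\|_1<\varepsilon$. By (\ref{exit}), for large $T$,
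\[
\sum_{t<T}Q\big(d_\sigma(\omega^t)>0\big)\le4Tp^*/\varepsilon\le p.
\]
So the indicator of $\{d_\sigma>0\}$ belongs to $\mathcal X$. Every $\omega^t$ in the domain of $\chi$ has positive $Q$-probability. Condition (c) therefore forces $\chi=1$ where $d_\sigma>0$, and $\chi=0$ where $d_\sigma<0$. As $\chi^\circ=\chi$ whenever the phase stays open, player $0$ best replies at every history of the main phase. She best replies in the audit by Lemma \ref{Laudit}.

\paragraph{Step 7: The Transfer.}
By Steps 4 and 5, $\bar G=J(\varnothing)\ge-6Kp-\zeta\ge-1$ for large $T$. By the choice of $D$, an audit contributes at most zero to (\ref{uptransfer}). After a defection or a closing at a bad history,
\[
r_j\le C_1T-K+\rho D+1=-\Delta T+\rho D+1.
\]
A closing at a good history occurs at some $t\ge\theta T$, so for $\delta$ near $1$,
\[
r_j\le-\theta\Delta T+\rho D+2.
\]
Since $\rho D=O(1)$, both bounds are below $-M$ for large $T$. With $T$ fixed, the length and the transfers are bounded uniformly in $\delta$. This completes the proof of Lemma \ref{Lsup}, and hence of Theorem \ref{T1}. \qed

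\section{Proofs of Proposition \ref{P1} and Theorem \ref{T2}}\label{appF}

\begin{proof}[Proof of Proposition \ref{P1}]
By (\ref{wLL}), every action has a nonnegative expected reward. By (\ref{wIC}), the objective in (\ref{wdef}) is then at least $\max_{a_i}u_i(a_i,\alpha_{-i},\beta)\ge\underline v_i$. If player $i$ best replies at $(\alpha,\beta)\in\Gamma$, then $g=0$ is feasible. This covers static equilibria and the last condition in the proposition.

Suppose signals are conditionally independent, and let $(\alpha,\beta)$ attain $\underline v_i$. Let $g$ be the estimator of the nonnegative function $a_i\mapsto\underline v_i-u_i(a_i,\alpha_{-i},\beta)$. Conditioning on $x_i$ does not change its mean given $(a,b,z)$, so (\ref{wLL}) holds. Every action yields $\underline v_i$, so (\ref{wIC}) holds and $\underline w_i=\underline v_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
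Conditional on her history, player $0$'s action is independent of player $1$'s action and is a best reply to its distribution. So player $1$'s expected payoff in every period is at most $\overline v_1$.

If $b\in\BR(\alpha)$ and $\BR(\alpha')=\{b\}$, then $b$ is the unique best reply to every strict mixture of $\alpha$ and $\alpha'$. Hence $V$ is the convex hull of $u_1(\Gamma)$, and it contains $[\underline v_1,\overline v_1]$. By Theorem \ref{T1}, each point of $(\underline w_1,\overline v_1)$ belongs to $E(\delta)$ for $\delta$ near $1$. If this interval is empty, Proposition \ref{P1} implies that a static equilibrium yields $\overline v_1$. This proves the first statement.

If $|B|=2$, then player $0$ is indifferent between her actions at $\alpha^\dagger$, so $\underline v_1=\min_{\beta\in\Delta(B)}\max_au_1(a,\beta)$. Player $1$ secures this amount by best replying to his forecast in each period. Thus $E(\delta)\subset[\underline v_1,\overline v_1]$, and the second statement follows from the previous paragraph.
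\end{proof}

\end{document}
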